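\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumerate,geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\newenvironment{proofclaim}{\begin{proof}[Proof of the claim]}{\end{proof}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\bigabs}[1]{\bigl\lvert #1 \bigr\rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\allowdisplaybreaks

\begin{document}

\title[Asymptotic velocities for the Choquard equation]{Asymptotic velocities and localized states for the time-dependent Choquard equation}
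\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the large-time behavior of the Choquard equation
\[
 i\partial_t\psi+\tfrac12\Delta\psi+(V*|\psi|^p)|\psi|^{p-2}\psi=0
 \qquad\text{in }(0,+\infty)\times\mathbb R^N,
\]
with a decaying potential $V$ of arbitrary sign. The results apply to every finite-energy solution of the three-dimensional Schr\"odinger--Newton equation, without symmetry or smallness. The distribution of $x/t$ under $|\psi|^2$ has a limit. Every asymptotic profile travels with the velocity of an atom of this limit and radiates neither in the future nor in the past. Along a sequence of times, the solution resolves into solutions that stay localized forever. For Newton's kernel and data of finite variance, the limit characterizes the resolution into groundstates and gives a criterion for modified scattering.
\end{abstract}

\maketitle

\section{Introduction}

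This work is about the time-dependent Choquard equation
\begin{equation}\label{C}\tag{$\mathcal C$}
 i\partial_t\psi+\tfrac12\Delta\psi+\bigl(V*\abs{\psi}^p\bigr)\abs{\psi}^{p-2}\psi=0
\end{equation}
on $\R^N$, $N\ge1$, with an exponent $p\ge2$ and an even, real self-interaction potential $V$. Its flow preserves the \emph{mass} $M=\int\abs{\psi}^2$ and the \emph{energy}
\[
 \cE(\psi)=\frac12\int_{\R^N}\abs{\nabla\psi}^2-\frac1pD(\psi),
 \qquad\text{where}\quad
 D(\psi)=\int_{\R^N}\bigl(V*\abs{\psi}^p\bigr)\abs{\psi}^p .
\]

The case $N=3$, $p=2$, $V(x)=1/\abs{x}$, which we call the \emph{Newtonian case}, is the Choquard--Pekar or Schr\"odinger--Newton equation \cite{Lieb,MPT}. All its solutions in $H^1(\R^3)$ are global \cite{GV}. Its \emph{groundstates} are unique \cite{Lieb} and orbitally stable \cite{CL}. The stationary theory for Riesz potentials is surveyed in \cite{MVS}; see \cite{FLZ,XZZ} for recent uniqueness results. Battaglia and Van Schaftingen \cite{BVS} have constructed groundstates, by a translation-invariant method, for sign-changing and anisotropic potentials that tend to $-\infty$ at infinity. For such potentials and $p=2$, the energy alone prevents the mass from splitting.

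When $V$ decays the mass can split, and the basic question is what an \emph{arbitrary} solution turns into. The soliton resolution conjecture predicts, at least generically, solitary waves with asymptotically constant velocities together with radiation. In the Newtonian case, data that are small in weighted spaces scatter with a logarithmic phase correction \cite{HN}, and there are multisolitons along hyperbolic and parabolic Newtonian orbits \cite{KMR,Wu}.

Large solutions have mostly been studied for local nonlinearities. Tao has treated the radial cubic equation in $\R^3$ \cite{Tao04} and, without symmetry, mass-supercritical equations in dimensions $N\ge5$ \cite{Tao07}. He left open there whether the components have asymptotic velocities, and whether two of them can pass a soliton back and forth forever. Liu and Soffer \cite{LS} have studied weakly localized states for radial solutions. Limits along subsequences of the rescaled density, and their atoms, appear in Jia's work on the $H^{1/2}$-critical equation \cite{Jia}; see also the work of Hassell, Jia and Wu \cite{HJW} on scattering in cones.

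The main obstacle in the Newtonian case is that \emph{smallness in the energy space gives no information}. The scaling $\psi\mapsto\kappa^2\psi(\kappa^2t,\kappa x)$ makes any solution small in $H^1$, there are solitary waves of arbitrarily small mass, and so nothing bounds the number of components. In addition the interaction has long range, and it has the wrong sign in the Morawetz identities.

Our aim is to describe large solutions by an argument that uses no small-data theory and no sign, symmetry or homogeneity of the potential, apart from its evenness. Let $\mu_t$ be the image of the measure $\abs{\psi(t,x)}^2\dif x$ under the map $x\mapsto x/t$.

\begin{theorem}\label{thmVelocity}
Let $N\ge1$, $p\ge2$, and let $V\in C^1(\R^N\setminus\{0\})$ be even and satisfy
\begin{align}
 \tag{$V_1$}\label{V1}
 &\abs{V(x)}+\abs{x}\abs{\nabla V(x)}\le C\bigl(\abs{x}^{-\gamma_0}+\abs{x}^{-\gamma_1}\bigr)
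 \quad\text{with }0<\gamma_0\le\gamma_1<N,\\
 \tag{$V_2$}\label{V2}
 &\tfrac1p\bigl(1-\tfrac{\gamma_1}{2N}\bigr)>\tfrac12-\tfrac1N .
\end{align}
If $\psi$ is a bounded solution of \eqref{C} on $[0,+\infty)$, then $\mu_t$ converges narrowly, as $t\to+\infty$, to a measure $\mu$ with mass $M$ and finite second moment. Moreover, if the compact set $K\subset\R^N$ contains no atom of $\mu$, then
\begin{equation}\label{eqOutgoing}
 \lim_{T\to+\infty}\frac1T\int_T^{2T}\int_{tK}\bigabs{\bigl(-i\nabla-\tfrac xt\bigr)\psi}^2\dif x\dif t=0 .
\end{equation}
\end{theorem}

\begin{definition}
A \emph{bounded solution} on an interval $I$ is a function $\psi\in L^\infty(I;H^1(\R^N))$ that satisfies \eqref{C} in the sense of distributions. A bounded solution on $\R$ is \emph{localized} if there are points $x(t)$ such that
\[
 \lim_{r\to+\infty}\,\sup_{t\in\R}\int_{\abs{x-x(t)}>r}\abs{\psi(t)}^2=0 .
\]
\end{definition}

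The assumptions hold for the Riesz potentials $\abs{x}^{\alpha-N}$ when $p\ge2$ and $(N-2)p<N+\alpha$. They also allow sign-changing potentials $\abs{x}^{-\gamma_1}-\abs{x}^{-\gamma_0}$, anisotropic potentials $\abs{x}^{-1}-\abs{Ax}^{-1}$ in $\R^3$, and the screened Newton kernels in dimensions one and two. If $N(p-2)+\gamma_1<2$, as in the Newtonian case, every datum in $H^1(\R^N)$ generates a bounded solution on $\R$.

The next result describes the part of the solution that does not disperse. We write $2^*=2N/(N-2)$ if $N\ge3$ and $2^*=+\infty$ otherwise, and
\begin{equation}\label{eqLambda}
 \lambda(\tau)=
 \begin{cases}
 \bigl((2+\tau)\log(2+\tau)\bigr)^{2/3}&\text{in the Newtonian case},\\
 (1+\tau)^{1-\delta}&\text{otherwise},
 \end{cases}
\end{equation}
where $\delta\in(0,1)$ depends only on $N$, $p$, $\gamma_0$ and $\gamma_1$.

\begin{theorem}\label{thmResolution}
Under the assumptions of Theorem~\ref{thmVelocity}, let $t_n\to+\infty$. Up to a subsequence, there exist an at most countable, possibly empty, family of nonzero bounded solutions $\phi_k$ on $\R$ and points $x^k_n$, with $\abs{x_n^k-x_n^{k'}}\to\infty$ for $k\ne k'$, such that for every $t\in\R$ and $q\in(2,2^*)$ one has $\psi(t_n+t,x_n^k+\cdot)\rightharpoonup\phi_k(t)$ in $H^1(\R^N)$ and
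\begin{equation}\label{eqResolution}
 \lim_{K\to\infty}\limsup_{n\to\infty}\,\Bigl\lVert\psi(t_n+t)-\sum_{k\le K}\phi_k(t,\cdot-x_n^k)\Bigr\rVert_{L^q}=0 .
\end{equation}
Moreover:
\begin{enumerate}[\upshape(i)]
\item $x_n^k/t_n$ converges to an atom $v_k$ of $\mu$, and $\sum_{k:\,v_k=v}\norm{\phi_k}_{L^2}^2\le\mu(\{v\})$ for every $v$;
\item no profile radiates: there are functions $\varepsilon_k$ tending to $0$ at infinity such that
\[
 \int_{\abs{x-v_kt}>r}\abs{\phi_k(t)}^2\le\varepsilon_k(r)+C\,\frac{\lambda(\abs{t})}{r}
 \qquad\text{for all }t\in\R\text{ and }r>0;
\]
\item there exists a sequence $t_n\to+\infty$ for which all the profiles $\phi_k$ are localized.
\end{enumerate}
\end{theorem}

Theorems \ref{thmVelocity} and \ref{thmResolution} are counterparts of a theorem of Marchal and Saari \cite{MS}: in a motion of finitely many gravitating bodies that expands at most linearly, each position is $v_kt+O(t^{2/3})$. The exponent $2/3$ in \eqref{eqLambda} is also that of the parabolic two-solitons of \cite{KMR}.

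In the Newtonian case the measure $\mu$ says more. By Lieb's theorem \cite{Lieb} there is $E_0>0$ such that
\begin{equation}\label{eqLieb}
 \cE(f)\ge-E_0m^3\qquad\text{if }f\in H^1(\R^3)\text{ and }\norm{f}_{L^2}^2=m,
\end{equation}
with equality exactly when $f$ is the groundstate $Q_m$, up to a translation and a constant phase. By scaling, $D(Q_m)=4E_0m^3$.

\begin{theorem}\label{thmEnergy}
In the Newtonian case, assume that $\psi(0)\in H^1(\R^3)$ and $x\psi(0)\in L^2(\R^3)$. Then the binding energy $b:=\frac12\int\abs{v}^2\dif\mu(v)-\cE(\psi)$ satisfies
\begin{equation}\label{eqBinding}
 b=\lim_{T\to+\infty}\frac1{4T}\int_0^TD(\psi(t))\dif t
 \qquad\text{and}\qquad
 0\le b\le E_0\sum_{v}\mu(\{v\})^3 .
\end{equation}
Moreover:
\begin{enumerate}[\upshape(i)]
\item if $b>0$, then $\liminf_{t\to+\infty}D(\psi(t))\ge2b$, so that the family of profiles is never empty; if $b=0$, then $\int_0^TD(\psi(t))\dif t=O(T^{1-c})$ for some $c>0$;
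\item the upper bound in \eqref{eqBinding} is attained if and only if, in every decomposition \eqref{eqResolution}, each atom $v$ carries exactly one profile, and this profile is initially $e^{iv\cdot x}Q_{\mu(\{v\})}$ up to a translation and a phase;
\item for all $v_0\in\R^3$ and $t\ge0$,
\[
 \int_{\R^3}\abs{x-v_0t}\,\abs{\psi(t,x)}^2\dif x\le t\int_{\R^3}\abs{v-v_0}\dif\mu(v)+C\lambda(t).
\]
\end{enumerate}
\end{theorem}

Finally, the only obstruction to scattering is a concentration of $\mu$.

\begin{theorem}\label{thmScattering}
Under the assumptions of Theorem~\ref{thmEnergy}, suppose that
\begin{equation}\label{eqKato}
 \lim_{r\to0}\,\sup_{y\in\R^3}\int_{B_r(y)}\frac{\dif\mu(v)}{\abs{y-v}}=0 .
\end{equation}
Then $\mu=\abs{a}^2\dif v$ for some $a\in L^2(\R^3)$ such that, with $\Phi=\abs{\cdot}^{-1}*\mu$,
\[
 \lim_{t\to+\infty}\,\bigl\lVert\psi(t)-t^{-3/2}e^{i\abs{x}^2/(2t)+i\Phi(x/t)\log t}\,a(x/t)\bigr\rVert_{L^2}=0 .
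\]
\end{theorem}

The condition \eqref{eqKato} holds as soon as $\mu(B_r(y))\le Cr^{1+\eta}$ for some $\eta>0$.

These results do not amount to the full soliton resolution conjecture. We do not prove that localized solutions are solitary waves, and when \eqref{eqKato} fails we do not prove that the remainder in \eqref{eqResolution} is a modified free wave.

The proofs rest on one estimate, Proposition~\ref{propConvex}. For every unit vector $e$, the moment
\[
 u(t,s)=\int_{\R^N}(x\cdot e-s)_+\abs{\psi(t,x)}^2\dif x
\]
is \emph{jointly convex} in $(t,s)$, up to an error $C\lambda(\tau)$ on time intervals of length $\tau$. The defect of convexity is essentially the force across the hyperplane $x\cdot e=s$, which is large when the hyperplane cuts a soliton. We therefore relax $u$ by a sup-convolution in $s$. The relaxed function only sees hyperplanes near which there is little mass, wherever the solitons are and however many they are.

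Several ingredients come from elsewhere. Adapting a convex function to the clusters by taking a maximum is Graf's idea in linear many-body scattering \cite{Graf}, used by Derezi\'nski for long-range interactions \cite{Der}. Virial identities for one-dimensional marginals are used in \cite{PV} and, for blow-up, in \cite{Blowup}. Sup-convolutions and their contact sets belong to the theory of viscosity solutions \cite{LL,Jensen}. Theorem~\ref{thmResolution}~(iii) is related to the extraction of one compact profile by Duyckaerts, Kenig and Merle \cite{DKM}, and its proof uses pair functionals like those of Mukherjee and Varadhan \cite{MV}.

Section~\ref{secConvex} contains the convexity estimate. Theorems \ref{thmVelocity} and \ref{thmResolution} are proved in Section~\ref{secVelocity}, and Theorems \ref{thmEnergy} and \ref{thmScattering} in Section~\ref{secNewton}.

\section{Convexity of the relaxed moments}\label{secConvex}

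We work under the assumptions of Theorem~\ref{thmVelocity} and we set $\rho=\abs{\psi}^2$ and $j=\operatorname{Im}(\bar\psi\nabla\psi)$. Constants $C$ may depend on the equation and on $\psi$, and exponents $c\in(0,1)$ on $N$, $p$, $\gamma_0$ and $\gamma_1$. They never depend on the variables $e$, $t$, $s$, $\beta$, $\ell$ and $R$ below.

For $i\in\{0,1\}$ let $q_i=2Np/(2N-\gamma_i)$. By \eqref{V2}, we have $2\le p<q_i<2^*$. Two classical inequalities will be needed.

\begin{proposition}[{\cite[Theorem 4.3]{LiebLoss}, \cite[Lemma I.1]{Lions}}]
For every $f\in H^1(\R^N)$,
\begin{equation}\label{eqHLS}
 \iint\frac{\abs{f(x)}^p\abs{f(x')}^p}{\abs{x-x'}^{\gamma_i}}\dif x\dif x'\le C\norm{f}_{L^{q_i}}^{2p},
\end{equation}
and the same holds for every $f\in L^{q_i}(\R^N)$. If $q\in(2,2^*)$, there is $\vartheta\in(0,q)$ such that for every union $\Omega$ of cubes $Q$ of diameter $1$ taken from a grid,
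\begin{equation}\label{eqLions}
 \int_\Omega\abs{f}^q\le C\norm{f}_{H^1}^{q-\vartheta}\sup_{Q\subset\Omega}\norm{f}_{L^2(Q)}^{\vartheta}.
\end{equation}
\end{proposition}

In this form, \eqref{eqLions} follows by summing $\norm{f}_{L^q(Q)}^q\le C\norm{f}^{q-2}_{L^q(Q)}\norm{f}_{H^1(Q)}^2$ and interpolating the first factor between $L^2(Q)$ and $H^1(Q)$.

By \eqref{V1} and the Hardy--Littlewood--Sobolev inequality, the nonlinearity is the sum of two maps $L^{q_i}\to L^{q_i'}$ that are Lipschitz on bounded sets. Hence bounded solutions are continuous with values in $H^1$ and conserve mass and energy \cite[\S\S4.2--4.3]{Caz}. Strichartz estimates applied to difference quotients give $\nabla\psi\in L^2_{\mathrm{loc}}([0,+\infty);L^{q_i})$. This regularity justifies, by mollification, the equation $\partial_t\rho+\operatorname{div}j=0$ and the usual virial identity: if $\nabla\varphi$ is smooth and bounded with all its derivatives, then
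\begin{equation}\label{eqVirial}
\begin{split}
 \frac{\mathrm d}{\mathrm dt}\int\nabla\varphi\cdot j
 ={}&\int\nabla^2\varphi[\nabla\psi,\nabla\bar\psi]-\frac14\int\rho\,\Delta^2\varphi
 -\Bigl(1-\frac2p\Bigr)\int\Delta\varphi\,(V*\abs{\psi}^p)\abs{\psi}^p\\
 &+\frac1p\iint\bigl(\nabla\varphi(x)-\nabla\varphi(x')\bigr)\cdot\nabla V(x-x')\,\abs{\psi(x)}^p\abs{\psi(x')}^p .
\end{split}
\end{equation}

Fix a unit vector $e$. Let $h_0(s)=s_+$ and, for $\ell\ge1$, let
\[
 h_\ell(s)=\tfrac\ell2\log\bigl(1+e^{2s/\ell}\bigr),\qquad
 \omega_\ell(s)=h_\ell''(s)=\tfrac1{2\ell}\cosh^{-2}(s/\ell).
\]
Thus $\int\omega_\ell=1$ and $h_\ell=h_0*\omega_\ell$. Since $\rho$ need not have a first moment, we define, for $\ell=0$ and for $\ell\ge1$,
\[
 u_\ell(t,s)=\int\bigl(h_\ell(x\cdot e-s)-h_0(x\cdot e)\bigr)\rho(0,x)\dif x
 +\int_0^t\!\!\int h_\ell'(x\cdot e-s)\,j\cdot e\dif x\dif t',
\]
and we write $u=u_0$. The continuity equation gives
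\begin{equation}\label{eqDifference}
 u_\ell(t,s)-u_{\ell'}(t,s')=\int\bigl(h_\ell(x\cdot e-s)-h_{\ell'}(x\cdot e-s')\bigr)\rho(t,x)\dif x .
\end{equation}
Therefore $u_\ell$ is convex in $s$, and
\[
 -M\le\partial_su_\ell\le0,\qquad\abs{\partial_tu_\ell}\le C,\qquad0\le u_\ell-u\le C\ell .
\]
Let $\ell\ge1$. By \eqref{eqVirial} with $\varphi(x)=h_\ell(x\cdot e-s)$, the function $u_\ell$ is of class $C^2$ with bounded second derivatives, and for every $\beta\in\R$
\begin{equation}\label{eqHessian}
 (\partial_t+\beta\partial_s)^2u_\ell(t,s)=\int\omega_\ell(x\cdot e-s)\bigabs{(-i\partial_e-\beta)\psi}^2\dif x+\cR_\ell(t,s).
\end{equation}
Here, with $z=x-x'$,
\begin{multline*}
 \cR_\ell(t,s)=-\frac14\int\omega_\ell''(x\cdot e-s)\rho
 -\Bigl(1-\frac2p\Bigr)\iint\omega_\ell(x\cdot e-s)V(z)\abs{\psi(x)}^p\abs{\psi(x')}^p\\
 +\frac1p\iint\Bigl(\int_0^1\omega_\ell\bigl((x'+\theta z)\cdot e-s\bigr)\dif\theta\Bigr)(z\cdot e)\,\partial_eV(z)\,\abs{\psi(x)}^p\abs{\psi(x')}^p .
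\end{multline*}
This remainder is small where the mass is small.

\begin{lemma}\label{lemRemainder}
Let $\ell\ge1$ and $t\ge0$. If $\Gamma\subset\R$ is a Borel set such that $\int_{\abs{x\cdot e-s}\le3\ell^{3/2}}\rho(t)\le m$ for every $s\in\Gamma$, then
\[
 \int_\Gamma\abs{\cR_\ell(t,s)}\dif s\le C(\ell^{-c}+m^c).
\]
\end{lemma}

\begin{proof}
We may assume that $m\le M$. The first term of $\cR_\ell$ contributes at most $C\ell^{-2}$. In the other two we integrate first in $s$ and use \eqref{V1}. Let $\Omega=\{x:\operatorname{dist}(x\cdot e,\Gamma)<2\ell^{3/2}\}$. We distinguish three kinds of pairs $(x,x')$.

The pairs with $\abs{z}>\ell$ contribute at most $C\ell^{-\gamma_0}\norm{\psi}_{L^p}^{2p}\le C\ell^{-\gamma_0}$.

If $\abs{z}\le\ell$ and one of the two points is not in $\Omega$, then the projection of the segment $[x,x']$ lies at distance at least $\ell^{3/2}$ from $\Gamma$. The integral of $\omega_\ell$ over $s\in\Gamma$ is then at most $Ce^{-\sqrt\ell}$, and by \eqref{eqHLS} these pairs contribute at most $Ce^{-\sqrt\ell}$.

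The pairs in $\Omega\times\Omega$ contribute at most $C\sum_i\norm{\psi}_{L^{q_i}(\Omega)}^{2p}$, again by \eqref{eqHLS}. A cube of diameter $1$ that meets $\Omega$ has mass at most $m$, so this is bounded by $Cm^c$ in view of \eqref{eqLions}.
\end{proof}

For $R\ge2$ we take $\ell=\sqrt R$ and we introduce the \emph{relaxed moment}
\begin{equation}\label{eqRelaxed}
 w_R(t,s)=\max_{\sigma\in\R}\Bigl(u_\ell(t,\sigma)-\frac{(s-\sigma)^2}{2R}\Bigr).
\end{equation}
Let $\sigma(t,s)$ be the largest maximizer, which is an upper semicontinuous function. It satisfies
\begin{equation}\label{eqSigma}
 \sigma=s+R\,\partial_su_\ell(t,\sigma)\in[s-MR,s],
\end{equation}
so that
\begin{equation}\label{eqSandwich}
 u(t,s)\le w_R(t,s)\le u_\ell(t,s-MR)\le u(t,s)+CR .
\end{equation}
Writing $\sigma=\sigma(t,s)$, we set
\[
 G_R(t,s)=\int\omega_\ell(x\cdot e-\sigma)\bigabs{\partial_e\abs{\psi}}^2\dif x,
 \qquad
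 F_R(t,s)=\max\bigl\{0,\,-G_R(t,s)-\cR_\ell(t,\sigma)\bigr\}.
\]

\begin{lemma}\label{lemRelaxed}
For all $s,\beta\in\R$ and $0\le\tau\le t$, the function $g(t)=w_R(t,s+\beta t)$ satisfies
\begin{equation}\label{eqSecondDifference}
 g(t+\tau)+g(t-\tau)-2g(t)\ge-\int_{t-\tau}^{t+\tau}\bigl(\tau-\abs{t'-t}\bigr)F_R(t',s+\beta t')\dif t' .
\end{equation}
Moreover, for every $t\ge0$,
\begin{equation}\label{eqF}
 \int_\R F_R(t,s)\dif s\le CR^{-c}.
\end{equation}
\end{lemma}

\begin{proof}
The function $g$ is the maximum over $a\in\R$ of the functions
\[
 g_a(t)=u_\ell(t,s+\beta t+a)-a^2/(2R),
\]
whose second derivatives are bounded uniformly in $a$. Hence $g$ is semiconvex. It has a second-order expansion almost everywhere, and the singular part of the measure $g''$ is nonnegative. At a point $t$ where the expansion exists, $g$ is touched from below by $g_a$ with $s+\beta t+a=\sigma(t,s+\beta t)$. By \eqref{eqHessian} and the inequality $\abs{(-i\partial_e-\beta)\psi}\ge\abs{\partial_e\abs{\psi}}$, we get
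\[
 g''(t)\ge g_a''(t)\ge-F_R(t,s+\beta t).
\]
This proves \eqref{eqSecondDifference}.

Now fix $t$. The maximality of $\sigma=\sigma(t,s)$ gives, for $r\ge\ell$,
\[
 u_\ell(t,\sigma+4r)+u_\ell(t,\sigma-4r)-2u_\ell(t,\sigma)\le16r^2/R .
\]
By \eqref{eqDifference}, the left-hand side is $\int\chi(x\cdot e-\sigma)\rho$ with $\chi=(4r-\abs{\cdot})_+*\omega_\ell\ge0$. On $[-r,r]$ we have $\chi\ge2r\tanh1\ge r$. Thus
\begin{equation}\label{eqContact}
 \int_{\abs{x\cdot e-\sigma}\le r}\rho(t)\le\frac{16r}R\qquad\text{for every }r\ge\ell .
\end{equation}

Let $s_1<s_2$ and $\sigma_i=\sigma(t,s_i)$. Comparing each maximizer with the other one in \eqref{eqRelaxed} and adding, we obtain $\sigma_1\le\sigma_2$. By \eqref{eqSigma} and the convexity of $u_\ell(t,\cdot)$, it follows that $\sigma_2-\sigma_1\ge s_2-s_1$. Hence, for every Borel function $f\ge0$,
\begin{equation}\label{eqExpanding}
 \int_\R f(\sigma(t,s))\dif s\le\int_\R f .
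\end{equation}
We apply this to $f=\mathbf 1_\Gamma\abs{\cR_\ell(t,\cdot)}$, where $\Gamma$ is the set of all $\sigma$ that satisfy \eqref{eqContact}. Lemma~\ref{lemRemainder} with $m=48R^{-1/4}$ then gives \eqref{eqF}.
\end{proof}

For Newton's kernel, the term $G_R$ allows an almost optimal bound.

\begin{lemma}\label{lemNewton}
In the Newtonian case, $\int_{s_0}^{s_0+R}F_R(t,s)\dif s\le CR^{-1}(\log R)^2$ for all $t\ge0$ and $s_0\in\R$.
\end{lemma}

\begin{proof}
The second term of $\cR_\ell$ vanishes, and $\abs{(z\cdot e)\partial_eV(z)}\le1/\abs{z}$. The first term has norm at most $C\ell^{-2}=C/R$ in $L^1(\mathrm ds)$. So does the contribution of the pairs with $\abs{z}\le1/R$, by Hardy's inequality and the bound $\abs{z}^{-1}\le R^{-1}\abs{z}^{-2}$. By \eqref{eqExpanding}, both bounds persist after composition with $\sigma(t,\cdot)$.

Let $\nu(a)$ be the integral of $\rho(t)$ over the plane $x\cdot e=\sigma(t,s)+a$, and let $\bar\omega(a,a')$ be the mean value of $\omega_\ell$ between $a$ and $a'$. The pairs with $\abs{z}>1/R$ contribute to $\abs{\cR_\ell(t,\sigma)}$ at most
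\[
 S=\iint\frac{\bar\omega(a,a')}{\abs{a-a'}+1/R}\,\nu(a)\nu(a')\dif a\dif a' .
\]
It is thus enough to prove that $S\le G_R+CR^{-2}(\log R)^2$.

Consider first the region $\abs{a-a'}\ge\ell$, where $d:=\max\{\abs{a},\abs{a'}\}\ge\ell/2$. If $\abs{a-a'}\ge d/2$, then $\bar\omega\le2/d$. Otherwise $\bar\omega\le2\ell^{-1}e^{-d/\ell}$. In both cases the kernel is at most $Cd^{-2}$. By \eqref{eqContact}, this region contributes at most
\[
 C\sum_{k\ge0}(2^k\ell)^{-2}\min\{2^k\ell/R,1\}^2\le CR^{-2}\log R .
\]

In the region $\abs{a-a'}<\ell$ we have $\bar\omega(a,a')\le C\sqrt{\omega_\ell(a)\omega_\ell(a')}$, and Young's convolution inequality bounds the contribution by $C\log R\int\omega_\ell\nu^2$. Let $\varpi=\ell\omega_\ell\le1$. By \eqref{eqContact}, $\int\varpi^{1/4}\nu\le C\ell/R=C/\ell$. Since $\abs{\varpi'}\le2\varpi/\ell$, the Cauchy--Schwarz inequality gives
\[
 \sup\varpi^{3/4}\nu\le\int\abs{(\varpi^{3/4}\nu)'}
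 \le\frac C\ell\int\varpi^{3/4}\nu+2(\ell G_R)^{1/2}\Bigl(\int\varpi^{1/2}\nu\Bigr)^{1/2}
 \le C\bigl(R^{-1}+G_R^{1/2}\bigr).
\]
Therefore
\[
 C\log R\int\omega_\ell\nu^2\le\frac{C\log R}{R}\bigl(R^{-1}+G_R^{1/2}\bigr)\le G_R+CR^{-2}(\log R)^2. \qedhere
\]
\end{proof}

We can now remove the relaxation.

\begin{proposition}[Almost convexity]\label{propConvex}
Let $s,\beta\in\R$ and $f(t)=u(t,s+\beta t)$. If $0\le t_0<t_1<t_2$ and $d=\min\{t_1-t_0,t_2-t_1\}$, then
\[
 \frac{f(t_1)-f(t_0)}{t_1-t_0}\le\frac{f(t_2)-f(t_1)}{t_2-t_1}+C\,\frac{\lambda(d)}d .
\]
\end{proposition}

\begin{proof}
We average \eqref{eqSecondDifference} over the parallel lines with intercept in $[s,s+R]$. By \eqref{eqSandwich} and since $\abs{\partial_su}\le M$,
\[
 2f(t)-f(t+\tau)-f(t-\tau)\le CR+\frac{\tau^2}R\sup_{t',s_0}\int_{s_0}^{s_0+R}F_R(t',s')\dif s' .
\]
We take $\delta=c/(2+c)$ in \eqref{eqLambda}, with $c$ given by \eqref{eqF}, and we choose $R=2\lambda(\tau)$. By \eqref{eqF}, or by Lemma~\ref{lemNewton} in the Newtonian case,
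\begin{equation}\label{eqMidpoint}
 2f(t)-f(t+\tau)-f(t-\tau)\le C\lambda(\tau)\qquad\text{for }0\le\tau\le t .
\end{equation}

We conclude by the usual iteration for approximately midconvex functions (see \cite{NN}). Subtracting an affine function, we may assume that $f(t_0)=f(t_2)=0$. For $t\in[t_0,t_2]$, let $d(t)$ be the distance from $t$ to the endpoints. One of the points $t\pm d(t)$ is an endpoint, and the other one, $t'$, satisfies $d(t')\le2d(t)$. By \eqref{eqMidpoint}, $f(t)\le\frac12f(t')+C\lambda(d(t))$. Since $f$ is bounded on $[t_0,t_2]$, iterating gives
\[
 f(t_1)\le C\sum_{k\ge0}2^{-k}\lambda(2^kd)\le C\lambda(d),
\]
which implies the statement.
\end{proof}

\section{Asymptotic velocities for the Choquard equation}\label{secVelocity}

Proposition~\ref{propConvex} is first applied on intervals that start at $t=0$. This gives the measure $\mu$.

\begin{proof}[Proof of Theorem~\ref{thmVelocity}]
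\setcounter{claim}{0}
We proceed in three steps.

\begin{claim}
The limit $U(\beta)=\lim_{t\to+\infty}u(t,\beta t)/t$ exists, locally uniformly in $\beta$. For all $t\ge0$, $\tau>0$ and $s,\beta\in\R$,
\begin{equation}\label{eqUpper}
 u(t+\tau,s+\beta\tau)-u(t,s)\le\tau U(\beta)+C\lambda(\tau).
\end{equation}
\end{claim}

\begin{proofclaim}
Define first $U(\beta)$ as the lower limit. Since $u$ is Lipschitz, it is finite and it is the same along all lines of slope $\beta$. Letting $t_2\to+\infty$ in Proposition~\ref{propConvex}, we get \eqref{eqUpper}. Taking $t=s=0$ and $\tau\to+\infty$ in \eqref{eqUpper}, we see that the upper limit is at most $U(\beta)$. The convergence is locally uniform because the functions are $M$-Lipschitz in $\beta$.
\end{proofclaim}

\begin{claim}
The measures $\mu_t$ converge narrowly to a measure $\mu$ with finite second moment.
\end{claim}

\begin{proofclaim}
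If $\varphi$ is bounded and $1$-Lipschitz, the continuity equation gives $\norm{\varphi\psi(t)}_{L^2}\le\norm{\varphi\psi(0)}_{L^2}+Ct$. With $\varphi(x)=\min\{\abs{x},At\}$, we obtain by dominated convergence
\[
 \limsup_{t\to+\infty}\int\min\{\abs{y},A\}^2\dif\mu_t(y)\le C\qquad\text{for every }A>0 .
\]
Hence $(\mu_{t_n})$ is tight whenever $t_n\to+\infty$, and every limit point $\mu$ has mass $M$ and finite second moment. By \eqref{eqDifference}, the second derivative of $\beta\mapsto u(t,\beta t)/t$ is the image of $\mu_t$ under $y\mapsto y\cdot e$. The corresponding image $\mu^e$ of $\mu$ is therefore $U''$. These images, for all $e$, determine the Fourier transform of $\mu$, so that the limit point is unique.
\end{proofclaim}

For $e\in\R^N$, let $\kappa_T[e]$ be the image under $(t,x)\mapsto x/t$ of the measure
\[
 T^{-1}\mathbf 1_{[T,2T]}(t)\,\abs{e\cdot(-i\nabla-x/t)\psi}^2\dif x\dif t .
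\]
This defines measures $\kappa_T$ with values in the nonnegative quadratic forms, which are locally bounded uniformly in $T$. The next claim implies \eqref{eqOutgoing}.

\begin{claim}
Every vague limit point $\kappa$ of $\kappa_T$, as $T\to+\infty$, is carried by the atoms of $\mu$.
\end{claim}

\begin{proofclaim}
Fix a unit vector $e$, a compact set $J\subset\R$, a number $\ell\ge1$, and a nonnegative $\zeta\in C_c^\infty(0,+\infty)$ equal to $1$ on $[1,2]$. Uniformly for $\beta\in J$,
\[
 \int\zeta\Bigl(\frac tT\Bigr)\frac{\mathrm d^2}{\mathrm dt^2}u_\ell(t,\beta t)\dif t
 =\int\zeta''(\theta)\frac{u_\ell(T\theta,\beta T\theta)}T\dif\theta
 \longrightarrow U(\beta)\int\theta\zeta''(\theta)\dif\theta=0 .
\]
We integrate over $\beta\in J$, set $s=\beta t$ and use \eqref{eqHessian}:
\begin{multline*}
 \int\zeta\Bigl(\frac tT\Bigr)\int_{tJ}\int\omega_\ell(x\cdot e-s)\bigabs{(-i\partial_e-\tfrac st)\psi}^2\dif x\dif s\,\frac{\mathrm dt}t\\
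 \le o(1)+\int\zeta\Bigl(\frac tT\Bigr)\int_{tJ}\abs{\cR_\ell(t,s)}\dif s\,\frac{\mathrm dt}t .
\end{multline*}
Let $m_J=\sup_{\beta\in J}\mu^e(\{\beta\})$. By narrow convergence and the compactness of $J$, Lemma~\ref{lemRemainder} applies to $\Gamma=tJ$ with $m=m_J+o(1)$. On the left we keep only $\abs{s-x\cdot e}\le\ell$, where $s/t=x\cdot e/t+O(\ell/t)$. Letting $T\to+\infty$ and then $\ell\to+\infty$, we obtain
\[
 \kappa[e]\bigl(\{y:y\cdot e\in\operatorname{int}J\}\bigr)\le Cm_J^c ,
\]
with $C$ independent of $J$. If $J$ runs through shrinking closed neighborhoods of a compact set that contains no atom of $\mu^e$, then $m_J\to0$. By inner regularity, $\kappa[e]$ is carried by the set of points $y$ such that $\mu(\{v:(v-y)\cdot e=0\})>0$. If $y$ is not an atom of $\mu$, then by Fubini's theorem this condition fails for almost every unit vector $e$. Averaging over $e$, we conclude that the trace of $\kappa$ vanishes outside the atoms of $\mu$.
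\end{proofclaim}

This completes the proof.
\end{proof}

To study the profiles, we apply Proposition~\ref{propConvex} on intervals of fixed length at late times. This is where its uniformity in $t$ and $s$ matters.

\begin{proof}[Proof of Theorem~\ref{thmResolution}]
\setcounter{claim}{0}
By the profile decomposition of bounded sequences in $H^1$ \cite{Gerard}, \cite[Proposition 3.1]{HK}, there are, up to a subsequence, at most countably many mutually diverging sequences $(x_n^k)_n$ with the following properties. Each sequence $\psi(t_n,x_n^k+\cdot)$ has a nonzero weak limit, and $\psi(t_n,x_n+\cdot)\rightharpoonup0$ along any subsequence on which $\abs{x_n-x_n^k}\to\infty$ for every $k$.

Since $\partial_t\psi$ is bounded in $H^{-1}$, every sequence $\psi(t_n+\cdot,x_n+\cdot)$ has a subsequence that converges in $L^q_{\mathrm{loc}}(\R^N)$ for all $q<2^*$, locally uniformly in time. The limit is a bounded solution on $\R$. Indeed, in $V*\abs{\psi}^p$ the contribution of a bounded region converges by the Hardy--Littlewood--Sobolev inequality, and the rest is small because $V$ vanishes at infinity and $\psi$ is bounded in $L^p$. A diagonal argument thus gives the solutions $\phi_k$. Their masses $m_k$ satisfy $\sum_km_k\le M$.

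Let $\Lambda_r(a)=(1-\abs{a}/r)_+$ and
\[
 P_r(f)=\iint\Lambda_r(\abs{x-x'})\abs{f(x)}^2\abs{f(x')}^2\dif x\dif x' .
\]

\begin{claim}\label{claimDecomposition}
For every $t\in\R$, \eqref{eqResolution} holds, and $P_r(\psi(t_n+t))\to\sum_kP_r(\phi_k(t))$ for every $r>0$.
\end{claim}

\begin{proofclaim}
If $\abs{x_n-x_n^k}\to\infty$ for every $k$, then any limit of $\psi(t_n+\cdot,x_n+\cdot)$ vanishes at time $0$, and hence at all times by conservation of mass. Therefore every nonzero weak limit of translates of the remainder in \eqref{eqResolution} is a translate of some $\phi_k(t)$ with $k>K$. The largest mass of this remainder in a cube of fixed size is thus at most $\sup_{k>K}m_k+o(1)$. By asymptotic orthogonality, its $H^1$ norm is at most $C+o(1)$, with $C$ independent of $K$. Now \eqref{eqResolution} follows from \eqref{eqLions}.

In the same way, the pairs with $x\notin\bigcup_{k\le K}B_A(x_n^k)$ contribute to $P_r(\psi(t_n+t))$ at most
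\[
 M\Bigl(\sup_{k>K}m_k+\max_{k\le K}\int_{\abs{x}\ge A-r}\abs{\phi_k(t)}^2\Bigr)+o(1).
\]
The contribution of the other pairs converges, by strong local convergence. We let $A\to\infty$ and then $K\to\infty$.
\end{proofclaim}

Since $(\mu_{t_n})$ is tight and $m_k>0$, each sequence $(x_n^k/t_n)_n$ is bounded, and we may assume that it converges to some $v_k$. The assertion (i) then follows from the narrow convergence of $\mu_{t_n}$.

\begin{claim}\label{claimRay}
Let $s_n/t_n\to\beta$. Then, for every $t\in\R$,
\[
 \limsup_{n\to\infty}\,\bigabs{u(t_n+t,s_n+\beta t)-u(t_n,s_n)-tU(\beta)}\le C\lambda(\abs{t}).
\]
\end{claim}

\begin{proofclaim}
We may assume that $t\ne0$. Let $\beta_n=s_n/t_n$, $f_n(t')=u(t',\beta_nt')$ and $T_n=\min\{t_n,t_n+t\}$. We have $f_n(0)=0$. For large $n$, Proposition~\ref{propConvex} and \eqref{eqUpper} give
\[
 \frac{f_n(T_n)}{T_n}-C\frac{\lambda(\abs{t})}{\abs{t}}
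 \le\frac{f_n(t_n+t)-f_n(t_n)}t
 \le U(\beta_n)+C\frac{\lambda(\abs{t})}{\abs{t}} .
\]
Both $f_n(T_n)/T_n$ and $U(\beta_n)$ tend to $U(\beta)$. Finally, $f_n(t_n+t)$ differs from $u(t_n+t,s_n+\beta t)$ by at most $M\abs{t}\abs{\beta_n-\beta}$.
\end{proofclaim}

\begin{claim}
The assertion \textup{(ii)} holds.
\end{claim}

\begin{proofclaim}
Fix $k$ and $e$, and let $\nu_n^t$ be the image of $\rho(t_n+t,x)\dif x$ under $x\mapsto(x-x_n^k-v_kt)\cdot e$. By \eqref{eqDifference}, $r\int\Lambda_r\dif\nu_n^t$ is the second difference, with step $r$, of $u(t_n+t,\cdot)$ at the point $(x_n^k+v_kt)\cdot e$. We apply Claim~\ref{claimRay} with $\beta=v_k\cdot e$ and $s_n=x_n^k\cdot e+a$, for $a\in\{-r,0,r\}$. The terms $tU(\beta)$ cancel, so that
\[
 \limsup_{n\to\infty}\,\Bigl\lvert\int\Lambda_r\dif\nu_n^t-\int\Lambda_r\dif\nu_n^0\Bigr\rvert\le C\frac{\lambda(\abs{t})}r .
\]
Let $\nu$ be a vague limit point of $(\nu_n^0)$. It is a finite measure, independent of $t$. For $r'>r$, the function $\Lambda_{r'}-\Lambda_r$ is nonnegative and compactly supported. By Fatou's lemma,
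\[
 \int(\Lambda_{r'}-\Lambda_r)\bigl((x-v_kt)\cdot e\bigr)\abs{\phi_k(t,x)}^2\dif x
 \le\int(1-\Lambda_r)\dif\nu+C\frac{\lambda(\abs{t})}r .
\]
We let $r'\to\infty$ and we sum over an orthonormal basis of vectors $e$. Since $1-\Lambda_r(a)=\min\{1,\abs{a}/r\}$ and $\int(1-\Lambda_r)\dif\nu\to0$ as $r\to\infty$, this gives (ii).
\end{proofclaim}

It remains to prove (iii). The numbers $L_r=\liminf_{t\to+\infty}P_r(\psi(t))$ increase to a limit $L\le M^2$ as $r\to\infty$. We choose $t_n\ge n$ such that $P_n(\psi(t_n))\le L+1/n$, and we extract the profiles. Since $P_r\le P_n$ for $n\ge r$, Claim~\ref{claimDecomposition} at $t=0$ gives $\sum_kP_r(\phi_k(0))\le L$. Letting $r\to\infty$, we get $\sum_km_k^2\le L$. On the other hand, the same claim gives $\sum_kP_r(\phi_k(t))\ge L_r$ for \emph{every} $t\in\R$. Hence
\begin{equation}\label{eqPairs}
 \sup_{t\in\R}\sum_k\iint_{\abs{x-x'}\ge r}\abs{\phi_k(t,x)}^2\abs{\phi_k(t,x')}^2
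 \le\sup_{t\in\R}\sum_k\bigl(m_k^2-P_r(\phi_k(t))\bigr)\le L-L_r .
\end{equation}
Fix $k$, and choose $r_0$ with $L-L_{r_0}<m_k^2/2$. By \eqref{eqPairs}, for each $t$ some ball $B_{r_0}(x(t))$ contains half of the mass of $\phi_k(t)$. By \eqref{eqPairs} again, the mass of $\phi_k(t)$ outside $B_{r+r_0}(x(t))$ is at most $2(L-L_r)/m_k$. Thus $\phi_k$ is localized.
\end{proof}

\section{Groundstates and scattering for Newton's kernel}\label{secNewton}

In this section we are in the Newtonian case and $x\psi(0)\in L^2(\R^3)$. We write $D(t)=D(\psi(t))$ and
\[
 Y(t)=\int\abs{x}^2\rho(t),\qquad k(t)=\bigl\lVert(-i\nabla-\tfrac xt)\psi(t)\bigr\rVert_{L^2}^2 .
\]
The virial identity and the expansion of the square give
\begin{equation}\label{eqVariance}
 Y''=4\cE+D,\qquad k-D=2\cE-\frac{Y'}t+\frac Y{t^2}.
\end{equation}
The pseudoconformal law \cite{GV} follows, in the two forms
\begin{equation}\label{eqPseudo}
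 \bigl(t^2(k-D)\bigr)'=-tD,\qquad\bigl(t(k-D)\bigr)'=-k .
\end{equation}

After adding a constant to $u_\ell$ and $w_R$, we have $u_\ell(t,s)=\int h_\ell(x\cdot e-s)\rho(t)$. Since $Y(t)\le C(1+t)^2$, we also have
\begin{equation}\label{eqU}
 U(\beta)=\int(v\cdot e-\beta)_+\dif\mu(v).
\end{equation}
We first show that no energy is lost at infinite velocities.

\begin{lemma}\label{lemVariance}
Let $\Sigma=\int\abs{v}^2\dif\mu$. Then $Y(T)\le\Sigma T^2+CT^{2-c}$ for $T\ge8$. Moreover $Y(t)/t^2\to\Sigma$ and $Y'(t)/t\to2\Sigma$.
\end{lemma}

\begin{proof}
By \eqref{eqSandwich},
\begin{equation}\label{eqL1}
 \int_0^\infty(w_R-u)(t,s)\dif s\le\int_{-MR}^0u_\ell(t,s)\dif s+\int_\R(u_\ell-u)(t,s)\dif s\le CR(R+t).
\end{equation}
Let $f_\beta(t)=u(t,\beta(t+1))$ and $R=T^{1/3}$. By \eqref{eqSecondDifference} with $t=\tau=T$,
\[
 2f_\beta(T)-f_\beta(2T)\le w_R(0,\beta)+(w_R-u)\bigl(2T,\beta(2T+1)\bigr)+\int_0^{2T}tF_R\bigl(t,\beta(t+1)\bigr)\dif t .
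\]
The three terms on the right are nonnegative. By \eqref{eqL1} and \eqref{eqF}, their integrals over $\beta>0$ are at most $CR^2$, $CR$ and $CTR^{-c}$. Hence
\[
 \int_0^\infty\Bigl(\frac{f_\beta(T)}T-\frac{f_\beta(2T)}{2T}\Bigr)_+\dif\beta\le CT^{-c}.
\]
Summing this estimate over the times $2^nT$, we get $\int_0^\infty(f_\beta(T)/T-U(\beta))_+\dif\beta\le CT^{-c}$. In view of \eqref{eqU}, this implies
\[
 \frac1{T(T+1)}\int(x\cdot e)_+^2\rho(T)\le\int(v\cdot e)_+^2\dif\mu+CT^{-c}.
\]
The upper bound follows by summing over the vectors of an orthonormal basis and their opposites. By narrow convergence, $\liminf Y(t)/t^2\ge\Sigma$. Thus the functions $\theta\mapsto Y(T\theta)/T^2$ converge to $\Sigma\theta^2$. Their second derivatives are bounded by \eqref{eqVariance}, so their first derivatives converge as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmEnergy}]
By Lemma~\ref{lemVariance} and \eqref{eqVariance},
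\begin{equation}\label{eqLimits}
 \frac1T\int_0^TD\to2\Sigma-4\cE=4b,\qquad k(t)-D(t)\to2\cE-\Sigma=-2b .
\end{equation}
In particular $b\ge0$ and $\liminf D(t)\ge2b$. If $b=0$, then $2\cE=\Sigma$ and
\[
 \int_0^T(T-t)D(t)\dif t=Y(T)-Y(0)-TY'(0)-\Sigma T^2\le CT^{2-c},
\]
which gives the decay in (i).

Consider a decomposition \eqref{eqResolution}, with masses $m_k$. By \eqref{eqResolution} with $q=12/5$ and the Hardy--Littlewood--Sobolev inequality,
\begin{equation}\label{eqDSplit}
 D(t_n)\to\sum_kD(\phi_k(0)).
\end{equation}
This completes the proof of (i). The sequence $(-i\nabla-x/t_n)\psi(t_n)$ is bounded in $L^2$, and its translates by $x_n^k$ converge weakly to $(-i\nabla-v_k)\phi_k(0)$. Hence, by \eqref{eqLimits}, \eqref{eqLieb} and Theorem~\ref{thmResolution}~(i),
\[
 -b\ge\sum_k\cE\bigl(e^{-iv_k\cdot x}\phi_k(0)\bigr)\ge-E_0\sum_km_k^3\ge-E_0\sum_v\mu(\{v\})^3 .
\]
This proves \eqref{eqBinding}.

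If the two ends of this chain are equal, the last inequality forces each atom $v$ to carry exactly one profile, of mass $\mu(\{v\})$. The middle one forces $e^{-iv_k\cdot x}\phi_k(0)$ to be a groundstate. Conversely, if all decompositions have this form, then $D(t)\to4E_0\sum_v\mu(\{v\})^3$ by \eqref{eqDSplit}, and equality follows from \eqref{eqLimits}. This proves (ii).

For (iii), we take $t=s=0$ and $\beta=v_0\cdot e$ in \eqref{eqUpper}, we use \eqref{eqU}, and we average over the unit vectors $e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmScattering}]
\setcounter{claim}{0}
For $t\ge1$, let $\xi(t,y)=t^{3/2}e^{-it\abs{y}^2/2}\psi(t,ty)$. Then $\mu_t=\abs{\xi}^2\dif y$, $\norm{\nabla\xi}_{L^2}^2=t^2k$, and
\begin{equation}\label{eqComoving}
 i\partial_t\xi+\frac1{2t^2}\Delta\xi+\frac1t\Phi_t\,\xi=0,\qquad\Phi_t=\abs{\cdot}^{-1}*\mu_t .
\end{equation}
By \eqref{eqKato}, $\Phi$ is bounded and $\mu$ has no atom, so that $b=0$. By \eqref{eqPseudo},
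\begin{equation}\label{eqkD}
 k(t)\le D(t)+Ct^{-2}.
\end{equation}
Theorem~\ref{thmEnergy}~(i), applied on dyadic intervals, thus gives some $c_0\in(0,1/2)$ such that
\begin{equation}\label{eqr}
 r(t):=\int_t^\infty k(s)^{1/2}\,\frac{\mathrm ds}s\le Ct^{-c_0}.
\end{equation}
The measures $\mu_t$ solve a continuity equation whose velocity field has norm at most $k^{1/2}/t$ in $L^2(\mu_t)$. Hence the quadratic Wasserstein distance from $\mu_t$ to $\mu$ is at most $r(t)$ \cite[Theorem 8.3.1]{AGS}. In other words, there is a measure $\Pi=\Pi_t$ with marginals $\mu_t$ and $\mu$ such that $\int\abs{y-v}^2\dif\Pi(y,v)\le r(t)^2$.

\begin{claim}\label{claimCoupling}
There is $C$ such that, for every fixed $A\ge1$,
\[
 D(t)\le\frac Ct+\frac CA\,r(t)^2+o(1)\,k(t)\qquad\text{as }t\to+\infty .
\]
\end{claim}

\begin{proofclaim}
To a point $(y,v)$ we attach the numbers $d=\max\{\abs{y-v},\sqrt{A/t}\}$ and $\varrho=A/(td)\le d$. Primes refer to a second point. We have
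\[
 tD(t)=\iint\frac{\dif\Pi\dif\Pi'}{\abs{y-y'}} .
\]
Let $Z$ be the set of pairs with $\abs{y-y'}<\max\{d,d'\}$. Outside $Z$ we have $\abs{v-v'}\le3\abs{y-y'}$, and the contribution is at most $3M\norm{\Phi}_{L^\infty}$. Since $\mu(B_s(v))\le s\norm{\Phi}_{L^\infty}$, we get by symmetry
\[
 X:=\frac tA\iint_Z\max\{d,d'\}\dif\Pi\dif\Pi'\le\frac{2t}A\int d\,\mu(B_{3d}(v))\dif\Pi\le C\Bigl(\frac{t\,r(t)^2}A+1\Bigr).
\]
The pairs of $Z$ with $\abs{y-y'}\ge\varrho$ contribute at most $X$. For the other ones we use the local Hardy inequality
\[
 \int_{B_\varrho(y)}\frac{\abs{\xi(y')}^2}{\abs{y-y'}}\dif y'
 \le C\varrho\int_{B_\varrho(y)}\abs{\nabla\xi}^2+\frac C\varrho\,\mu_t(B_\varrho(y)),
\]
which we integrate with respect to $\Pi$. The second term gives at most $CX$. The first one gives at most
\[
 CA\,t\,k(t)\,\sup_{z\in\R^3}\int_{\abs{z-v}<2d}\frac{\dif\Pi}d .
\]
For any $d_0>0$, the points with $d>d_0$ contribute at most $d_0^{-3}\int d^2\dif\Pi=o(1)$ to the last integral. The other points contribute at most $2\int_{B_{2d_0}(z)}\abs{z-v}^{-1}\dif\mu(v)$. By \eqref{eqKato}, the supremum tends to $0$.
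\end{proofclaim}

\begin{claim}\label{claimDecay}
We have $r(t)^2+k(t)+D(t)\le C/t$ and $\int_1^\infty k<+\infty$.
\end{claim}

\begin{proofclaim}
Let $\epsilon=c_0/2$. By \eqref{eqkD} and Claim~\ref{claimCoupling} with $A$ large, we have for large $t$
\[
 -tr'(t)=k(t)^{1/2}\le Ct^{-1/2}+\epsilon\,r(t),
\]
that is, $-(t^\epsilon r)'\le Ct^{\epsilon-3/2}$. Since $t^\epsilon r\to0$ by \eqref{eqr}, we obtain $r\le Ct^{-1/2}$. The bounds on $k$ and $D$ follow, and the second identity in \eqref{eqPseudo} shows that $k$ is integrable.
\end{proofclaim}

\begin{claim}\label{claimEntropy}
For all $H\ge2$ and $t\ge1$, we have $\int_{\abs{\xi(t)}>H}\abs{\xi(t)}^2\le C/\log H$.
\end{claim}

\begin{proofclaim}
Let $\Theta_n\in C^1([0,+\infty))$ vanish on $[0,1]$ and satisfy $\Theta_n''(s)=s^{-1}\mathbf 1_{[1,n]}(s)$. Testing \eqref{eqComoving} against $\Theta_n'(\abs{\xi}^2)\xi\in H^1$, we get
\[
 \frac{\mathrm d}{\mathrm dt}\int\Theta_n(\abs{\xi}^2)
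 =\frac1{t^2}\int\Theta_n''(\abs{\xi}^2)\,\nabla\abs{\xi}^2\cdot\operatorname{Im}(\bar\xi\nabla\xi)\le2k(t).
\]
By Claim~\ref{claimDecay} and the Sobolev inequality at $t=1$, the integral $\int\Theta_n(\abs{\xi}^2)$ is bounded uniformly in $n$ and $t$. It remains to observe that $\Theta_n(s)$ increases to $s\log s-s+1$ for $s\ge1$.
\end{proofclaim}

We conclude by testing the equation against the solution itself, as Tsutsumi and Yajima \cite{TY} do, after a change of phase and a truncation. By scaling,
\[
 \bigl\lVert\abs{\cdot-y}^{-1}-\abs{\cdot-v}^{-1}\bigr\rVert_{L^2}=C\abs{y-v}^{1/2}.
\]
Hence $\norm{\Phi_t-\Phi}_{L^2}\le Ct^{-1/4}$. Similarly, the mollification $\tilde\Phi_t$ of $\Phi$ at the scale $t^{-1/4}$ satisfies $\norm{\tilde\Phi_t-\Phi}_{L^2}\le Ct^{-1/8}$. Let
\[
 \theta(t)=\int_1^t\tilde\Phi_s\,\frac{\mathrm ds}s,\qquad\eta=e^{-i\theta}\xi .
\]
Then $\abs{\nabla\theta}\le Ct^{1/4}$, and $\theta(t)-\Phi\log t$ converges in $L^2$. For $g\in H^1\cap L^\infty$, \eqref{eqComoving} gives
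\[
 \Bigl\lvert\frac{\mathrm d}{\mathrm dt}\langle\eta,g\rangle\Bigr\rvert
 \le C\frac{k^{1/2}}t\bigl(\norm{\nabla g}_{L^2}+t^{1/4}\norm{g}_{L^2}\bigr)+Ct^{-9/8}\norm{g}_{L^\infty}.
\]
By Claim~\ref{claimDecay}, $\eta(t)$ has a weak limit $a_0$ in $L^2$, and
\[
 \abs{\langle\eta(T)-a_0,g\rangle}
 \le C\Bigl(\frac1T\int_T^\infty k\Bigr)^{1/2}\norm{\nabla g}_{L^2}+CT^{-1/4}\norm{g}_{L^2}+CT^{-1/8}\norm{g}_{L^\infty}.
\]
We take $g=\eta(T)\min\{1,H/\abs{\eta(T)}\}$. Since $\norm{\nabla g}_{L^2}\le\norm{\nabla\eta(T)}_{L^2}\le CT^{1/2}$, the right-hand side tends to $0$ as $T\to+\infty$, for fixed $H$. By Claim~\ref{claimEntropy}, $\norm{g-\eta(T)}_{L^2}^2\le C/\log H$. Letting $H\to\infty$, we obtain $\langle\eta(T)-a_0,\eta(T)\rangle\to0$, so that $\eta(T)\to a_0$ strongly in $L^2$. Since $\theta-\Phi\log t$ converges in measure, $e^{-i\Phi\log t}\xi(t)$ converges in $L^2$ to some $a$. This is the announced asymptotic formula, and it implies that $\mu=\abs{a}^2\dif v$.
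\end{proof}

\end{document}
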